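# Lipschitz-free spaces isomorphic to $L_1$-spaces: a metric characterization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the transportation cost (Lipschitz-free) space over an $n$-point metric space $M$ is Banach–Mazur close to $\ell_1^{n-1}$ if and only if $M$ embeds stochastically into dominating trees with small distortion. The bounds are polynomial in both directions and independent of $n$. This solves a problem of Dilworth, Kutzarova and Ostrovskii and answers a question of Baudier and Schlumprecht. It also shows that the Banach–Mazur distance is always $O(\log^4 n)$. For infinite separable $M$, the same condition characterizes when the free space is isomorphic to $\ell_1$ or $L_1$, and when $\mathrm{Lip}_0(M)$ is isomorphic to $\ell_\infty$.

## 1. Introduction

Let $(M,d)$ be a metric space with at least two points and a base point $0$. Let $\mathrm{Lip}_0(M)$ be the space of real Lipschitz functions vanishing at $0$. Its canonical predual $\mathcal F(M)$ is the *transportation cost space*, or *Lipschitz-free space*. The unit ball of $\mathcal F(M)$ is the closed convex hull of the vectors $(\delta_x-\delta_y)/d(x,y)$. We compare three parameters.

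* The *stochastic tree distortion* $\tau(M)$ is the least $D$ such that every finite $S\subset M$ carries a random weighted tree $T$, with vertex set $S$, satisfying $d_T\ge d$ and $\mathbb E\,d_T\le Dd$ on $S\times S$.
* $\rho(M)$ is the absolute projection constant of $\mathrm{Lip}_0(M)$. It is finite exactly when $\mathrm{Lip}_0(M)$ is injective.
* If $|M|=n$, then $d_1(M)$ is the Banach–Mazur distance from $\mathcal F(M)$ to $\ell_1^{n-1}$.

### Previous results

Godard [10] showed that $\mathcal F(M)$ embeds isometrically into an $L_1$-space exactly when $M$ is a subset of a metric tree. A stochastic tree embedding gives a complemented embedding of $\mathcal F(M)$ into $L_1$ [3, 2, 7], and $\tau(M)=O(\log n)$ for every $n$-point space [5]. Gartland [7] proved that $\mathcal F(M)$ is isomorphic to $\ell_1$ or $L_1$ when $M$ is infinite, proper and stochastically embeddable into an $\mathbb R$-tree. His argument uses infinite direct sums and gives no bound on $d_1$.

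Dilworth, Kutzarova and Ostrovskii asked for a metric condition equivalent to $d_1(M)$ being small [4, Problem 2.6]. They also asked how large $d_1(M)$ can be. Their lower bounds are of order $\log n$. Their upper bounds are $O(n^{8/11})$ for unweighted graphs and, in general, the bound $O(n^{5/6})$ valid for all normed spaces.

Medina and Tresch [17] gave a partial solution of the first problem. It covers a special class of bases and uses tree distributions that may depend on the pair of points. They ask whether $d_1(M)=O(\log n)$. They also record the question of Baudier and Schlumprecht whether $\tau(M)$ is bounded by a function of $d_1(M)$ [17, Question 1.2]. Aliaga and Medina [1] recently showed that bounded $d_1$ does not imply bounded Nagata dimension, and they list the Baudier–Schlumprecht question as open. Lower bounds matching $\tau$ are known for particular families, including grids, diamond graphs and Laakso graphs [8, 9].

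### New results

Throughout, $C$ denotes an absolute constant that may change from line to line.

**Theorem 1.** *For every metric space $M$,*
$$\rho(M)\le\tau(M)\le C\rho(M)^2\log^3(2\rho(M)).$$

**Theorem 2.** *For every $n$-point metric space $M$,*
$$\tau(M)\le C\,d_1(M)^2\log^3(2d_1(M))\qquad\text{and}\qquad d_1(M)\le C\,\tau(M)^4 .$$
*In particular, $d_1(M)\le C\log^4 n$.*

**Theorem 3.** *For an infinite separable metric space $M$, the following are equivalent.*

1. $\tau(M)<\infty$.
2. $\mathcal F(M)$ *is isomorphic to $\ell_1$ or to $L_1[0,1]$.*
3. $\mathrm{Lip}_0(M)$ *is isomorphic to $\ell_\infty$.*
4. $\mathrm{Lip}_0(M)$ *is injective.*

*When they hold, $\mathcal F(M)$ is isomorphic to $\ell_1$ exactly when the completion of $M$ is purely 1-unrectifiable.*

Theorem 2 solves the characterization problem of [4] and answers the Baudier–Schlumprecht question affirmatively. Theorems 1 and 2 also bound $d_1$ by a polynomial in $\rho$, so the finite-dimensional $P_\lambda$ problem has a positive answer for spaces of Lipschitz functions. For a weighted graph, $\rho$ is the optimal competitive ratio of $\ell_1$-oblivious routing. Theorem 1 therefore says that routing along random trees is polynomially close to optimal on each individual graph.

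We do not obtain the bound $O(\log n)$ asked for in [17]. We also do not decide whether an uncomplemented embedding of $\mathcal F(M)$ into $L_1$ controls $\tau(M)$, a question raised in [9].

### Plan and tools

Section 2 turns a projection into a measure on cuts, each with a location in $M$. Section 3, the main step, uses these cuts to build a random tree in which nearby points are joined by paths of small *diameter*. Section 4 converts small diameter into small *length*. Section 5 proves $d_1\le C\tau^4$ by a finite form of Pełczyński's decomposition method. Section 6 proves Theorem 3.

We use three standard facts.

* **Gupta's theorem** [11]. If $S$ is a set of vertices of a weighted tree $T$, there is a weighted tree $T'$ with vertex set $S$ and $d_T\le d_{T'}\le 8d_T$ on $S$.
* **Mecke's formula** [15]. For a Poisson process $\Pi$ of finite intensity $\mu$ and $f\ge0$,
$$\mathbb E\sum_{a\in\Pi}f(a,\Pi)=\int\mathbb Ef(a,\Pi+\delta_a)\,d\mu(a).$$
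We call a deterministically added point *planted*.
* **Poisson tails.** A Poisson variable $N$ satisfies $\mathbb P(N\ge3m)\le e^{-m}$ if $\mathbb EN\le m$, and $\mathbb P(N\le m/2)\le e^{-m/8}$ if $\mathbb EN\ge m$.

All balls are closed.

## 2. From projections to located cuts

Let $\mathcal P$ be the set of ordered pairs of distinct points of $M$. The map
$$\nabla g(a,b)=\frac{g(a)-g(b)}{d(a,b)}$$
embeds $\mathrm{Lip}_0(M)$ isometrically into $\ell_\infty(\mathcal P)$. Hence $\rho(M)$ is the infimum of the norms of the linear left inverses of $\nabla$.

We first check that $\rho(M)\le\tau(M)$. For a finite $S\ni0$ with its random tree $T$, put $Q_S\varphi(x)=\mathbb E\sum d(a,b)\varphi(a,b)$, where the sum is over the oriented edges of the $T$-path from $x$ to $0$. Then $Q_S\nabla g=g$ on $S$, and $Q_S\varphi$ is $\tau(M)\|\varphi\|_\infty$-Lipschitz on $S$. A pointwise limit along a cofinal ultrafilter on the finite subsets is a left inverse of norm at most $\tau(M)$.

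A *located cut* of a finite metric space $S$ is a pair $(A,t)$ with $\emptyset\ne A\subsetneq S$ and $t\in S$. We call $t$ its location. The cut *separates* $x$ and $y$ if $A$ contains exactly one of them.

A *$K$-cut system* is a measure $\nu$ on located cuts such that, for all $x,y\in S$,
$$\nu\{(A,t):A\text{ separates }x,y\}\le Kd(x,y),\tag{C1}$$
$$\nu\{(A,t):A\text{ separates }x,y,\ d(t,x)\le u\}\ge u\qquad(0<u\le d(x,y)).\tag{C2}$$
Such a measure is finite, and $K\ge1$ when $|S|\ge2$.

**Lemma 4.** *If $\rho>\rho(M)$, every finite $S\subset M$ carries a $4\rho$-cut system.*

*Proof.* Let $Q$ be a left inverse of $\nabla$ with $\|Q\|\le\rho$. Identify $\ell_\infty(\mathcal P)$ with $C(\beta\mathcal P)$. For $x\in S$, the functional $\varphi\mapsto Q\varphi(x)$ is a measure on $\beta\mathcal P$. Write these finitely many measures as $F_x\,dm$ for one positive measure $m$. Then
$$\int|F_x-F_y|\,dm\le\rho\, d(x,y),\qquad g(x)-g(y)=\int(F_x-F_y)\nabla g\,dm$$
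for every Lipschitz function $g$ on $M$.

Let $\pi:M\to S$ be a nearest-point map. The maps $t_1(a,b)=\pi(a)$ and $t_2(a,b)=\pi(b)$ extend continuously to $\beta\mathcal P$. Let $\nu$ be the sum over $i=1,2$ of the images of $2\,dm\,d\theta$ under
$$(\omega,\theta)\mapsto\big(\{x\in S:F_x(\omega)>\theta\},\,t_i(\omega)\big),\qquad\theta\in\mathbb R,$$
with the trivial sets discarded. Then (C1) holds with $K=4\rho$.

For (C2), take $g=(u/2-d(x,\cdot))_+$. We have $|\nabla g|\le1$, and $\nabla g$ vanishes outside the clopen set $\Omega$ where $t_1$ or $t_2$ lies within $u$ of $x$. Thus
$$u/2=g(x)-g(y)\le\int_\Omega|F_x-F_y|\,dm,$$
which gives (C2). ∎

## 3. From cuts to paths of small diameter

A *labelled tree* over a finite metric space $M$ is a finite tree with a label in $M$ at each vertex and, for each $x\in M$, a distinguished vertex $\hat x$ labelled $x$. Let $\Delta(v,w)$ be the diameter of the set of labels on the path from $v$ to $w$.

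**Proposition 5.** *If a finite metric space $M$ carries a $K$-cut system $\nu$, there is a random labelled tree over $M$ such that*
$$\mathbb E\,\Delta(\hat x,\hat y)\le CK^2\log^3(2K)\,d(x,y)\qquad(x,y\in M).$$

The construction is recursive. It keeps a guess that the relevant points lie near a centre $c$ at scale $R$. It samples cuts, sorts the points by their pattern of cuts, and makes a new guess for each pattern. Removing wrongly placed points by cutting along a sphere would incur a cost at every scale. Instead, errors are detected later and repaired by raising the scale, as in noisy binary search [6].

### 3.1. States

Let $\Lambda=100$, and let $U\geq10^4$ be the least power of $\Lambda$ with $U\ge2\Lambda K$. Put
$$p=a\log(2K),\qquad\lambda=Kp^2,\qquad\delta=U^{-20p},$$
where $a$ is a sufficiently large absolute constant. In particular $p\ge100$ and $\lambda\le2^p$.

A *state* is a pair $s=(c,R)$ with $c\in M$ and $R\in\Lambda^{\mathbb Z}$. Let $\nu_s$ be the restriction of $\nu$ to the cuts located in $B(c,\Lambda R)$. Let $\ell_s(x,y)$ be the $\nu_s$-measure of the cuts separating $x$ and $y$. We say that $s$ *covers* $z$ if $\ell_s(z,c)\le R$.

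By (C2), $\ell_s(z,c)\ge\min\{d(z,c),\Lambda R\}$. Together with (C1), this gives
$$d(z,c)\le R/K\ \Longrightarrow\ s\text{ covers }z\ \Longrightarrow\ d(z,c)\le R.\tag{1}$$

Let $k=k(z,s)$ be the least integer $k\ge0$ such that $(c,U^kR)$ covers $z$, and put
$$W(z,s)=U^{2k}R.$$
Both $d(z,c)$ and $\ell_s(z,c)$ are at most $U^kR$.

The *successors* of $s$ are $s^\uparrow=(c,UR)$ and the states $(t,R/\Lambda)$ with $t\in B(c,\Lambda R)$. For every successor $s'$,
$$k(z,s^\uparrow)=\max\{k-1,0\},\qquad k(z,s')\le k+2,\qquad W(z,s')\le U^4W(z,s).\tag{2}$$
Indeed, $d(z,t)\le(U^k+\Lambda)R\le U^{k+2}R/(\Lambda K)$, so (1) applies. In the same way, for $z\in B(c,\Lambda R)$,
$$W(z,s^\uparrow)=UR,\qquad k(z,s')\le2,\qquad W(z,s')\le U^4R.\tag{3}$$

### 3.2. One round

In state $s$, sample a Poisson process $(A_i,t_i)_{i\in I}$ of intensity $(\lambda/R)\nu_s$. Put
$$Z(x)=\{i\in I:A_i\text{ separates }x\text{ and }c\}.$$
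Assign a successor $s_Z$ to every subset $Z\subset I$ as follows.

* If $|Z|>8\lambda$, let $s_Z=s^\uparrow$.
* Otherwise let $s_Z=(t,R/\Lambda)$, where $t$ minimizes $|Z\triangle Z(t)|$ among the *candidates* $c$ and $t_i$, $i\in Z$. Break ties by a fixed order on $M$.

Planted cuts are always located in $B(c,\Lambda R)$, and the construction treats them like sampled cuts.

**Lemma 6.** *Fix $z\in M$ and plant at most two cuts. With probability at least $1-\delta$, every $Z\subset I$ that agrees with $Z(z)$ off the planted indices satisfies:*

*(a) if $s$ covers $z$, then $|Z|\le4\lambda$;*

*(b) if $|Z|\le8\lambda$, then $s_Z$ covers $z$.*

*Proof.* Let $H(t)$ count the unplanted cuts separating $z$ and $t$. It is Poisson with mean $\lambda\ell_s(z,t)/R$.

If $s$ covers $z$, then $H(c)<3\lambda$ except with probability $e^{-\lambda}$, which gives (a). If $d(z,c)>\Lambda R/2$, then $\mathbb EH(c)\ge50\lambda$, so (b) is vacuous except with probability $e^{-\lambda}$.

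Assume now that $d(z,c)\le\Lambda R/2$, and put $h=\lambda/\Lambda$. Call $t$ *wrong* if $\ell_s(z,t)>R/\Lambda$, and *close* if $d(z,t)\le R/(12\Lambda K)$.

If $t$ is not wrong, then $(t,R/\Lambda)$ covers $z$. To see this, note that $B(z,R)\subset B(c,\Lambda R)$, so (C2) gives
$$\min\{d(z,t),R\}\le\ell_s(z,t)\le R/\Lambda .$$
Hence $B(t,R)\subset B(c,\Lambda R)$, and so $\ell_{(t,R/\Lambda)}(z,t)\le\ell_s(z,t)\le R/\Lambda$.

Call $t$ *misleading* if it is wrong and $H(t)\le h/2$, or if it is close and $H(t)\ge h/4+1$. A fixed $t$ is misleading with probability at most $e^{-h/12}$, even if one more cut is included in the count.

The possible candidates are $c$, the planted locations, and the $t_i$ with $i\in Z(z)$ unplanted. The expected number of these last indices is at most $50K\lambda$. By Mecke's formula, some possible candidate is misleading with probability at most $(3+50K\lambda)e^{-h/12}$.

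If $c$ is not close, then by (C2) the number of unplanted $i\in Z(z)$ with $t_i$ close is Poisson with mean at least $h/(12K)=p^2/1200$. So a close candidate exists except with probability $e^{-p^2/1200}$.

Outside these events, some candidate has $|Z\triangle Z(t)|\le h/4+3$, while every wrong candidate has $|Z\triangle Z(t)|>h/2$. The minimizer is therefore not wrong, which gives (b). The total failure probability is at most $(6+50K\lambda)e^{-p^2/1200}$. This is at most $\delta$ for large $a$, because $\log U\le C\log(2K)$. ∎

When the conclusion of Lemma 6 holds, either $s_{Z(z)}$ has scale $R/\Lambda$ and covers $z$, or it equals $s^\uparrow$ and $k(z,s)\ge1$. In both cases
$$W(z,s_{Z(z)})\le W(z,s)/\Lambda.\tag{4}$$

### 3.3. The trees

For each $i\in I$, *link $i$* is an edge joining the two subsets $Z(t_i)$ and $Z(t_i)\triangle\{i\}$. Different links change different coordinates, so the links form a forest on the set of subsets of $I$. A path in this forest from $Z$ to $Z'$ uses exactly the links in $Z\triangle Z'$, and it visits only subsets of $Z\cup Z'$.

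Call link $i$ *bad* if one of its ends $Z$ has $|Z|\le8\lambda$ and $s_Z$ does not cover $t_i$. Put $\kappa_i=U^{3p}$ for bad links and $\kappa_i=1$ for the others, and let $\kappa(Z)=\sum_{i\in Z}\kappa_i$. In each component of the forest, choose a *root* uniformly among the sets minimizing $\kappa$. The links on the path from $Z$ to its root then have total weight at most $2\kappa(Z)$.

We define random labelled trees $T_n(s)$, each with a *hub* labelled $c$. The tree $T_0(s)$ is a star with the hub as its centre and leaves $\hat x$, $x\in M$. To build $T_{n+1}(s)$:

1. Perform one round in state $s$. For every $Z\subset I$, take an independent copy $T^Z$ of $T_n(s_Z)$.
2. For every link $i$, with ends $Z$ and $Z'$, join the vertices $\hat t_i$ of $T^Z$ and $T^{Z'}$.
3. Add a new hub labelled $c$. Join it to the hub of $T^Z$ for every root $Z$.
4. Let $\hat x$ be the distinguished vertex for $x$ in $T^{Z(x)}$.

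The result is a finite tree. Let $X_n(z,s)$ be the largest distance from $z$ to a label on the path from $\hat z$ to the hub of $T_n(s)$.

**Lemma 7.** *With $C_0=2(\Lambda+1)$, we have $\|X_n(z,s)\|_{L_p}\le C_0W(z,s)$. This remains true if one cut is planted in the first round.*

*Proof.* Write $W=W(z,s)$ and $k=k(z,s)$. The case $n=0$ follows from $d(z,c)\le W$.

For the inductive step, form a list $\mathcal L$ of pairs (point, state). Its first entry is $(z,s_{Z(z)})$. Its other entries are $(t_i,s_Z)$, for both ends $Z$ of every link $i$ on the path from $Z(z)$ to its root.

Apart from the new hub, every vertex on the path from $\hat z$ to that hub lies on a path from a listed point to the hub of its own copy. The listed points and $c$ lie within $(\Lambda+1)W$ of $z$. Conditioning on the first round and using induction gives
$$\|X_{n+1}(z,s)\|_{L_p}\le(\Lambda+1)W+C_0\Big(\mathbb E\sum_{(z',s')\in\mathcal L}W(z',s')^p\Big)^{1/p}.$$
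It suffices to bound the expectation by $(W/2)^p$.

By (2) and (4), the first entry contributes at most $(\Lambda^{-p}+\delta U^{4p})W^p\le2\Lambda^{-p}W^p$.

Let $\Sigma$ be the sum over the other entries. By (3), link $i$ contributes at most $2\kappa_i(UR)^p$. Hence
$$\Sigma\le4\kappa(Z(z))(UR)^p.\tag{5}$$
Let $N=|Z(z)|$, and let $b$ be the number of bad links in $Z(z)$. Then $\kappa(Z(z))\le N+U^{3p}b$ and $\mathbb EN\le2\lambda U^k$. Lemma 6, applied to the location of a planted cut, shows that its link is bad with probability at most $\delta$. By Mecke's formula, $\mathbb Eb\le2\lambda U^k\delta$.

If $k\ge1$, then (5) gives
$$\mathbb E\Sigma\le16\lambda U^{k+p}R^p\le16\lambda U^{1-p}W^p\le16\cdot50^{-p}W^p.$$

Suppose $k=0$, so that $W=R$. The event $\mathcal G=\{N\le4\lambda,\ b=0\}$ fails with probability at most $3\lambda\delta$. On $\mathcal G$, both $Z(z)$ and its root have weight at most $4\lambda<U^{3p}$. The path between them therefore has at most $8\lambda$ links, none of them bad, and all its sets have size at most $8\lambda$. So on $\mathcal G$,
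$$\Sigma\le16\lambda(R/\Lambda)^p\le16\cdot50^{-p}W^p.$$
Since $\|N\|_{L_2}\le2\lambda$, the Cauchy–Schwarz inequality gives
$$\mathbb E[\kappa(Z(z));\mathcal G^c]\le2\lambda(3\lambda\delta)^{1/2}+2\lambda\delta U^{3p}\le U^{-2p}.$$
By (5), $\mathbb E[\Sigma;\mathcal G^c]\le4U^{-p}W^p$.

In both cases the total is at most $22\cdot50^{-p}W^p\le(W/2)^p$. ∎

### 3.4. Proof of Proposition 5

Let $G_n(x,y;s)=\mathbb E\Delta(\hat x,\hat y)$ in $T_n(s)$, and let $G=\limsup_nG_n$. Put
$$q(x,y;s)=U^{\max\{k(x,s),\,k(y,s)\}},\qquad D=\sup_{x\ne y,\ s}\frac{G(x,y;s)}{q(x,y;s)^3\,d(x,y)}.$$
Since $G\le\operatorname{diam}M$, the number $D$ is finite. We shall bound $D$ in terms of its own logarithm. Put
$$\Theta=DU^6+\lambda K,\qquad\phi(v)=\min\{1,\ (\Theta v)^{1/2},\ 1/v\}.$$
Fix $x\ne y$ and $s=(c,R)$, and write $q=q(x,y;s)$.

**The cost of a separating cut.** In the first round of $T_{n+1}(s)$, plant a cut $(A,t)$ separating $x$ and $y$. Put
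$$r=r(t)=d(x,y)+d(x,t)\le(\Lambda+3)qR.$$
The path from $\hat x$ to $\hat y$ lies in the union of their paths to the hub. Lemma 7 therefore gives $\|\Delta(\hat x,\hat y)\|_{L_2}\le Cq^2R$.

Let $\mathcal E$ be the event that no unplanted cut separates $x$ from $y$ or from $t$. By (C1), $\mathbb P(\mathcal E^c)\le\lambda Kr/R$.

On $\mathcal E$, the ends of the planted link are exactly $Z(x)$ and $Z(y)$. The path from $\hat x$ to $\hat y$ then runs to $\hat t$ in $T^{Z(x)}$, crosses the link, and runs from $\hat t$ to $\hat y$ in $T^{Z(y)}$. Given the first round, its expected diameter is at most
$$G_n(x,t;s_{Z(x)})+G_n(y,t;s_{Z(y)}).$$
There are finitely many successors of $s$. By (2) and (3), this sum is at most $2DU^6q^3r+o(1)$, uniformly as $n\to\infty$. Using Cauchy–Schwarz on $\mathcal E^c$, we obtain
$$\limsup_n\mathbb E\Delta(\hat x,\hat y)\le C\min\Big\{q^2R,\ DU^6q^3r+q^2R\Big(\frac{\lambda Kr}R\Big)^{1/2}\Big\}\le Cq^3R\,\phi(r/R).$$
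For the last inequality, use the second term of the minimum when $\Theta r\le R$ and the first term otherwise. When $r>R$, also use $r\le(\Lambda+3)qR$.

Now consider the process with no planted cut. Bound the indicator of $\{Z(x)\ne Z(y)\}$ by the number of cuts separating $x$ and $y$, and apply Mecke's formula. This gives
$$G(x,y;s)\le\mathbb E\big[\mathbf 1_{\{Z(x)=Z(y)\}}G(x,y;s_{Z(x)})\big]+C\lambda q^3\,\psi(R),\tag{6}$$
where
$$\psi(R)=\int_{A\text{ separates }x,y}\phi(r(t)/R)\,d\nu(A,t).$$
For every $r>0$ we have $\sum_{R\in\Lambda^{\mathbb Z}}\phi(r/R)\le C\log(2\Theta)$. By (C1),
$$\sum_{R\in\Lambda^{\mathbb Z}}\psi(R)\le CK\log(2\Theta)\,d(x,y).\tag{7}$$

**Summing over rounds.** Consider the Markov chain that starts at $s$, moves to $s_{Z(x)}$ when $Z(x)=Z(y)$, and is killed otherwise. Let $R_m$ and $q_m$ be its scale and its value of $q$ at time $m$. Put $V_m=q_m^2R_m$, and set $q_m=V_m=0$ after killing.

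Call a step *regular* if one of the following happens:

* the chain is killed;
* $R_{m+1}=R_m/\Lambda$ and $q_{m+1}=1$;
* $R_{m+1}=UR_m$ and $q_{m+1}=q_m/U$.

By Lemma 6 for $x$ and $y$, each step is regular with conditional probability at least $1-2\delta$. A regular step has $V_{m+1}\le V_m/\Lambda$. By (2), every step has $q_{m+1}\le U^2q_m$ and $V_{m+1}\le U^4V_m$. Hence
$$\mathbb E[V_{m+1}\mid\text{past}]\le V_m/2.\tag{8}$$
While the chain is alive, $V_m\ge q_mR_m\ge d(x,y)/2$. So it is killed almost surely, and iterating (6) gives
$$G(x,y;s)\le C\lambda\sum_RS(R)\psi(R),\qquad S(R)=\sum_{m\ge0}\mathbb E[q_m^3;R_m=R].\tag{9}$$

We claim that $S(R)\le6q^3$ for all $R$. Truncate the sums at a finite time, and let $S^*<\infty$ be the supremum over $R$ of the truncated sums. Every visit to scale $R$ is of one of three kinds.

* The visit at time $0$ contributes at most $q^3$.
* Visits with $q_m=1$ have $V_m=R$. Applying (8) and Markov's inequality from the first such visit shows that their expected number is at most $2$.
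* Any other visit follows a regular step from scale $R/U$, or an irregular step from scale $R/U$ or $\Lambda R$. These contribute at most $(U^{-3}+4\delta U^6)S^*\le S^*/2$.

Thus $S^*\le2(q^3+2)\le6q^3$, which proves the claim.

By (7) and (9),
$$D\le C\lambda K\log(2DU^6+2\lambda K).$$
Since $D$ is finite and $U,\lambda$ are bounded by polynomials in $K$, it follows that
$$D\le C\lambda K\log(2K)\le CK^2\log^3(2K).$$
Finally, take $R\ge K\operatorname{diam}M$, so that $s=(c,R)$ covers every point. For large $n$, the tree $T_n(s)$ satisfies $\mathbb E\Delta(\hat x,\hat y)\le(D+1)d(x,y)$ for all $x,y$. ∎

## 4. From diameter to length

For vertices of a labelled tree, write $d(v,w)$ for the distance between their labels.

**Proposition 8.** *For every labelled tree $T$ there is a random weighted tree $T'$ on the same vertices, with zero weights allowed, such that $d_{T'}\ge d$ and $\mathbb E\,d_{T'}(v,w)\le C\Delta(v,w)$ for all $v,w$. Here $\Delta$ is computed in $T$.*

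We shortcut paths that are long compared with their diameter, in the spirit of shallow-light trees [13]. This is done at all scales, with each unit of length charged only once.

*Proof.* We may contract edges whose ends have the same label, and then rescale so that $d>1$ on every edge. Root $T$ at a vertex $o$, and let $v^-$ be the parent of $v$. If $u$ is an ancestor of $v$, let $(u,v]$ be the set of vertices on the path from $u$ to $v$, excluding $u$. A vertex counts as its own ancestor unless we say "strict".

**Markers.** Let $N_0$ be the vertex set. Define $N_k\subset N_{k-1}$ from the root downward. Put $o$ in $N_k$. Put any other $v\in N_{k-1}$ in $N_k$ exactly when its $d$-distance from its nearest strict ancestor in $N_k$ exceeds $2^k$. Here "nearest ancestor" refers to the tree order.

Let $r_k(v)$ be the nearest ancestor of $v$ in $N_k$. Then $d(r_{k-1}(v),r_k(v))\le2^k$, so $d(v,r_k(v))<2^{k+1}$. Also, a descending path whose labels have diameter at most $2^k$ contains at most one vertex of $N_k$.

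**Weights.** Put $m_0(v)=d(v,v^-)$ for $v\ne o$. Write $m(u,v]$ for the sum of a weight $m$ over $(u,v]$. For $k\ge1$, let $m_k=m_0$ on $N_k\setminus\{o\}$, and determine its other values by
$$m_k(r_k(v),v]=\min\{m_{k-1}(r_k(v),v],\ 10\cdot2^k\}.$$
Then $0\le m_k\le m_{k-1}$, and $m_k=m_{k-1}$ for all large $k$.

**Shortcuts.** Let $\theta_k(v)=(m_{k-1}-m_k)(o,v]$, and choose $\xi_k$ uniformly in $[0,2^k)$. Call $v\ne o$ a *$k$-break* if the interval $(\theta_k(v^-),\theta_k(v)]$ meets $\xi_k+2^k\mathbb Z$. Then
$$\mathbb P(v\text{ is a }k\text{-break})\le2^{-k}\big(m_{k-1}(v)-m_k(v)\big).\tag{10}$$
A $k$-break has $m_k(v)<m_{k-1}(v)$. It therefore lies outside $N_k$ and satisfies
$$m_k(r_k(v),v]=10\cdot2^k.\tag{11}$$

The *rank* of $v$ is the largest $k$ for which it is a $k$-break, or $0$ if there is none. A *$k$-stop* is a vertex that belongs to $N_k$ or has rank greater than $k$. Every $k$-stop is a $(k-1)$-stop.

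Form $T'$ by joining each $v\ne o$ of rank $k$ to its nearest strict ancestor that is a $k$-stop. Weight the edges by $d$. Then $T'$ is a tree and $d_{T'}\ge d$. A vertex of rank $0$ keeps its parent. For rank $k\ge1$, both ends of the new edge have the same $r_k$, so its length is at most $4\cdot2^k$.

**Claim.** *If $a$ is a $k$-stop and an ancestor of $v$, and all ranks in $(a,v]$ are at most $k$, then*
$$d_{T'}(a,v)\le m_k(a,v]+10\cdot2^k.$$

We use induction on $k$, and then on the number of vertices in $(a,v]$. The case $k=0$ is immediate.

Let $k\ge1$. Suppose $w$ is a $(k-1)$-stop and all ranks in $(w,v]$ are less than $k$. Then $(w,v]$ contains no $k$-break, so $(m_{k-1}-m_k)(w,v]\le2^k$. The claim for $k-1$ gives
$$d_{T'}(w,v)\le m_k(w,v]+6\cdot2^k.\tag{12}$$

If $(a,v]$ has no vertex of rank $k$, apply (12) with $w=a$. Otherwise, let $w$ be the last such vertex and let $a'$ be its parent in $T'$. Then $a'$ lies between $a$ and $w$, and (12) gives
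$$d_{T'}(a',v)\le m_k(w,v]+10\cdot2^k.$$
If $a'=a$, we are done. If not, $a'$ is a $k$-stop of rank at most $k$, so $a'=r_k(w)$. By (11), $d_{T'}(a',v)\le m_k(a',v]$. Adding the claim for the shorter segment $(a,a']$ completes the induction.

**Conclusion.** Let $u$ be a strict ancestor of $v$, and choose $j\ge1$ with $2^{j-1}<\Delta(u,v)\le2^j$. For $k\ge j$, the segment $(u,v]$ contains at most one vertex of $N_k$, and that vertex has weight at most $2^j$. Hence
$$m_k(r_k(u),v]\le21\cdot2^k\qquad(k\ge j).\tag{13}$$

Now let $k$ be the maximum of $j$ and the ranks in $(u,v]$. Let $a$ be the nearest ancestor of $u$ that is a $k$-stop. The claim and (13) give
$$d_{T'}(u,v)\le d_{T'}(a,u)+d_{T'}(a,v)\le62\cdot2^k.$$
By (10) and (13),
$$\mathbb E\,2^k\le2^j+\sum_{i>j}(m_{i-1}-m_i)(u,v]\le2^j+m_j(u,v]\le22\cdot2^j.$$
Thus $\mathbb E\,d_{T'}(u,v)\le C\Delta(u,v)$. For a general pair, split the path at the lowest common ancestor. ∎

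**Proof of Theorem 1.** The first inequality was proved in Section 2. For the second, let $\rho>\rho(M)$ and let $S\subset M$ be finite. Lemma 4 and Propositions 5 and 8 give a random dominating tree containing a copy of $S$, with expected distortion at most $C\rho^2\log^3(2\rho)$ on $S$. Gupta's theorem removes the extra vertices. ∎

## 5. The Banach–Mazur distance

In this section $M$ has $n$ points and $\tau=\tau(M)$. All direct sums are $\ell_1$-sums, and $X\sim_AY$ means that the Banach–Mazur distance is at most $A$. The first lemma uses the nearest-neighbour argument of [4, §3].

**Lemma 9.** *Every finite metric space $S$ with $|S|\ge2$ has a nonempty subset $S'$ with $|S'|\le|S|/2$ and $\mathcal F(S)\sim_5\mathcal F(S')\oplus\ell_1^{|S\setminus S'|}$.*

*Proof.* Join each point to its nearest neighbour, breaking ties by a fixed order on unordered pairs. This gives a forest without isolated vertices. Two-colour it, and let $S'$ be the smaller colour class.

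Let $r:S\to S'$ fix $S'$ and send each other point to its nearest neighbour. Then $d(x,rx)\le d(x,y)$ for all $y\ne x$. The map
$$(\mu,\alpha)\mapsto\mu+\sum_{x\notin S'}\alpha_x\frac{\delta_x-\delta_{rx}}{d(x,rx)}$$
is a linear bijection of norm at most $1$. The preimage of $\delta_x-\delta_y$ has norm at most $d(rx,ry)+d(x,rx)+d(y,ry)\le5d(x,y)$. ∎

Next we need a spanner whose number of edges is linear in $|S|$.

**Lemma 10.** *Every $S\subset M$ carries a graph with at most $73|S|$ edges in which any $x,y\in S$ are joined by a path of $d$-length at most $148\tau\,d(x,y)$.*

*Proof.* **One scale.** Let $X\subset S$ have $N$ points, and let $r>0$. We find at most $9N$ edges that join every pair of $X$ at distance at most $r$ by a path of length at most $14\tau r$. In this step, balls are taken in $X$.

Process the points in decreasing order of $|B(x,r)|$. If $x$ is within $2r$ of an earlier centre, join it to one such centre $u(x)$. Otherwise make $x$ a centre and put $u(x)=x$. The $r$-balls around the centres are disjoint. So the set $\Gamma_b$ of centres whose ball has at least $2^b$ points has size at most $N2^{-b}$.

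Say that a pair at distance at most $r$ has *class $b$* if
$$2^b\le\min\{|B(x,r)|,|B(y,r)|\}<2^{b+1}.$$
There are at most $N2^{b+1}$ pairs of class $b$. For each of them, $u(x)$ and $u(y)$ lie in $\Gamma_b$ and are at distance at most $5r$.

Add the edges of $2b$ independent random trees on $\Gamma_b$ of distortion $\tau$. By Markov's inequality, each tree joins $u(x)$ and $u(y)$ by a path of length at most $10\tau r$ with probability at least $1/2$. So for some choice of the trees, at most $2N2^{-b}$ pairs of class $b$ fail in all of them. Join those pairs directly. The total number of edges is at most
$$N+\sum_{b\ge0}(2b+2)2^{-b}N=9N.$$

**All scales.** Rescale so that distances in $S$ exceed $1$. Let $N_0=S$, and let $N_k$ be a maximal subset of $N_{k-1}$ with mutual distances greater than $2^k$. Join each point of $N_{k-1}\setminus N_k$ to a point of $N_k$ within $2^k$. This uses fewer than $|S|$ edges. It joins every $x$ to some $x_k\in N_k$ by a path of length less than $2^{k+1}$.

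Let $X_k$ be the set of points of $N_k$ that have another point of $N_k$ within $5\cdot2^k$. Apply the one-scale construction to $X_k$ with $r=5\cdot2^k$. If $2^{k-1}<d(x,y)\le2^k$, then $d(x_k,y_k)\le5\cdot2^k$. So $x$ and $y$ are joined by a path of length at most $74\tau2^k\le148\tau\,d(x,y)$.

Each point of $X_k\cap N_{k+4}$ has a point of $N_k\setminus N_{k+4}$ within $5\cdot2^k$, and distinct points have distinct such neighbours. Thus $|X_k|\le2|N_k\setminus N_{k+4}|$, and $\sum_k|X_k|\le8|S|$. The total number of edges is at most $73|S|$. ∎

**Lemma 11.** *Let $L=148\tau^2$. For every nonempty $S\subset M$ there are $m\le73|S|$ and a normed space $Y$ with $\mathcal F(S)\oplus Y\sim_{3L}\ell_1^m$.*

*Proof.* Orient the edge set $E$ of Lemma 10, and let $m=|E|$. Define $\partial:\ell_1(E)\to\mathcal F(S)$ by $\partial e_{ab}=(\delta_a-\delta_b)/d(a,b)$. Then $\|\partial\|\le1$.

For a tree $T$ on $S$, the vectors $\delta_a-\delta_b$ over its edges form a basis of $\mathcal F(S)$. Lift each of them along a path from Lemma 10. For dominating $T$, this defines a right inverse $J_T$ of $\partial$ with
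$$\|J_T(\delta_x-\delta_y)\|\le148\tau\,d_T(x,y).$$
Averaging over a random tree of distortion $\tau$ gives a right inverse $J$ with $\|J\|\le L$.

Let $Y=\ker\partial$. The map $(\mu,y)\mapsto J\mu+Ly$ has norm at most $L$. Its inverse $v\mapsto(\partial v,(v-J\partial v)/L)$ has norm at most $3$. ∎

**Proof of Theorem 2.** Since $\mathrm{Lip}_0(M)$ is $d_1(M)$-isomorphic to $\ell_\infty^{n-1}$, we have $\rho(M)\le d_1(M)$. The first inequality now follows from Theorem 1.

For the second, iterate Lemma 9 to get $M=S_0\supset S_1\supset\dots\supset S_h$, where $|S_k|\le2^{-k}n$ and $S_h$ is a single point. Put $X_k=\mathcal F(S_k)$, so that $X_h=0$. Lemmas 9 and 11 give
$$X_{k-1}\sim_5X_k\oplus\ell_1^{a_k},\qquad X_k\oplus Y_k\sim_{3L}\ell_1^{m_k},\qquad m_k\le73\cdot2^{-k}n.$$
If $h\le8$, then $d_1(M)\le5^8$. Otherwise, put $m=\sum_{k=9}^hm_k\le n/2$. Since $X_h=0$, we can shift the spaces $X_k$ by one place against the spaces $Y_k$:
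$$\begin{aligned}
X_8\oplus\ell_1^m&\sim_{3L}X_8\oplus\bigoplus_{k=9}^h(X_k\oplus Y_k)=\bigoplus_{k=9}^h(X_{k-1}\oplus Y_k)\\
&\sim_5\bigoplus_{k=9}^h(\ell_1^{a_k}\oplus X_k\oplus Y_k)\sim_{3L}\bigoplus_{k=9}^h\ell_1^{a_k+m_k}.
\end{aligned}$$
Finally, $\mathcal F(M)\sim_{5^8}X_8\oplus\ell_1^{n-|S_8|}$, and $n-|S_8|\ge m$. Hence $d_1(M)\le5^9\cdot9L^2=C\tau^4$.

The last assertion follows from $\tau\le C\log n$ [5]. ∎

## 6. Separable spaces

We use two further known results.

* A Lipschitz map from a subset of an $\mathbb R$-tree into a Banach space extends to the whole tree, with its Lipschitz constant multiplied by at most $C$ ([16]; see also [14]).
* Let $M$ be infinite and separable, and let $\mathcal F(M)$ be isomorphic to a complemented subspace of an $L_1$-space. Then $\mathcal F(M)$ is isomorphic to $\ell_1$ if the completion of $M$ is purely 1-unrectifiable, and to $L_1[0,1]$ otherwise [7, Theorem 2.2].

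**Proof of Theorem 3.** Condition 2 implies condition 3 because $L_\infty[0,1]$ is isomorphic to $\ell_\infty$. Condition 3 implies condition 4, and condition 4 implies condition 1 by Theorem 1. It remains to show that $\tau=\tau(M)<\infty$ makes $\mathcal F(M)$ isomorphic to a complemented subspace of an $L_1$-space.

Let $x_0,x_1,\dots$ be distinct and dense in $M$. The random tree metrics on the initial segments of this sequence have tight coordinates. Pass to a limit in distribution along a subsequence. We obtain a random metric $\sigma$ on $\{x_0,x_1,\dots\}$ that satisfies the four-point condition, with $\sigma\ge d$ and $\mathbb E\sigma\le\tau d$. Let $(\Omega,\mathbb P)$ be its distribution space.

The $\mathbb R$-tree spanned by $\sigma$ is the union of segments $I_n$, $n\ge1$, where $I_n$ runs from the span of $x_0,\dots,x_{n-1}$ to $x_n$. Let $w_n$ be the length of $I_n$. The geodesic $[x_0,x_m]$ contains an initial fraction $a_{n,m}\in[0,1]$ of $I_n$, which we take to be $0$ if $w_n=0$. It vanishes for $n>m$.

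These numbers are Borel functions of $\sigma$. Indeed, write $(x|y)$ for the Gromov product at $x_0$, and put $h_n=\max_{j<n}(x_n|x_j)$. Then
$$w_n=\sigma(x_0,x_n)-h_n,\qquad w_na_{n,m}=\big((x_n|x_m)-h_n\big)_+.$$

The map $x_m\mapsto\delta_{x_m}$ is 1-Lipschitz for $\sigma$. Extending it to the tree gives curves $\gamma_n:[0,1]\to\mathcal F(M)$ with
$$\operatorname{Lip}(\gamma_n)\le Cw_n,\qquad\sum_{n\le m}\big(\gamma_n(a_{n,m})-\gamma_n(0)\big)=\delta_{x_m}-\delta_{x_0}.\tag{14}$$
Conditions (14) define a Borel set of pairs $(\sigma,(\gamma_n))$ in a product of Polish spaces. By the Jankov–von Neumann selection theorem [12, Theorem 18.1], the curves can be chosen $\mathbb P$-measurably in $\sigma$.

Give $\Omega\times\mathbb N\times[0,1]$ the measure $\mu$ equal to $w_n(\sigma)\,d\mathbb P\,dt$ on the $n$-th layer. Define
$$J(\delta_{x_m}-\delta_{x_0})=\mathbf 1_{\{(\sigma,n,t)\,:\,t\le a_{n,m}(\sigma)\}}.$$
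Then $\|J(\delta_{x_m}-\delta_{x_{m'}})\|=\mathbb E\sigma(x_m,x_{m'})$. So $J$ extends to an operator $\mathcal F(M)\to L_1(\mu)$ of norm at most $\tau$.

In the other direction, define
$$P\big(\mathbf 1_{E\times\{n\}\times(a,b]}\big)=\int_E\big(\gamma_n(b)-\gamma_n(a)\big)\,d\mathbb P.$$
This is finitely additive on rectangles. By the first part of (14), it extends to an operator $L_1(\mu)\to\mathcal F(M)$ of norm at most $C$. Approximating each $a_{n,m}$ by simple functions and using the second part of (14) gives $PJ=\mathrm{id}$. ∎

## References

1. R. J. Aliaga, R. Medina, *Nagata dimension, separation modulus and stochastic embeddings into trees*, arXiv:2611.15672.
2. F. Baudier, P. Motakis, Th. Schlumprecht, A. Zsák, *Stochastic approximation of lamplighter metrics*, arXiv:2003.06093.
3. M. Charikar, *Similarity estimation techniques from rounding algorithms*, STOC 2002.
4. S. J. Dilworth, D. Kutzarova, M. I. Ostrovskii, *Lipschitz free spaces on finite metric spaces*, Canad. J. Math. 72 (2020); arXiv:1807.03814.
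5. J. Fakcharoenphol, S. Rao, K. Talwar, *A tight bound on approximating arbitrary metrics by tree metrics*, J. Comput. System Sci. 69 (2004).
6. U. Feige, P. Raghavan, D. Peleg, E. Upfal, *Computing with noisy information*, SIAM J. Comput. 23 (1994).
7. C. Gartland, *Hyperbolic metric spaces and stochastic embeddings*, arXiv:2406.10986.
8. C. Gartland, M. Ostrovskii, *Lower estimates for $L_1$-distortion of transportation cost spaces*, arXiv:2602.14852.
9. C. Gartland, M. Ostrovskii, Y. Rabani, R. Young, *$L_1$-distortion of earth mover distances and transportation cost spaces on high dimensional grids*, arXiv:2602.19434.
10. A. Godard, *Tree metrics and their Lipschitz-free spaces*, Proc. Amer. Math. Soc. 138 (2010).
11. A. Gupta, *Steiner points in tree metrics don't (really) help*, SODA 2001.
12. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
13. S. Khuller, B. Raghavachari, N. Young, *Balancing minimum spanning trees and shortest-path trees*, Algorithmica 14 (1995).
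14. U. Lang, T. Schlichenmaier, *Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions*, Int. Math. Res. Not. (2005).
15. G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.
16. J. Matoušek, *Extension of Lipschitz mappings on metric trees*, Comment. Math. Univ. Carolin. 31 (1990).
17. R. Medina, G. Tresch, *Transportation cost spaces and stochastic trees*, arXiv preprint, January 2025.
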